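\documentclass[12pt]{amsart}
\usepackage{amssymb,url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{propone}{Proposition 1}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\newtheorem*{conv}{Conventions}

\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\dist}{dist}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\R}{\mathcal{R}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\renewcommand{\O}{\mathcal{O}}
\numberwithin{equation}{section}

\title[Complements of nested subpfaffian sets]{A short proof of the
theorem of the complement for nested subpfaffian sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 03C64; Secondary 14P10, 58A17}
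\keywords{O-minimal structures, Rolle leaves, model completeness}

\begin{document}

\begin{abstract}
Lion and Speissegger proved that the nested subpfaffian sets over an
o-minimal expansion $\R$ of the real field are closed under
complementation, provided that $\R$ admits analytic cell
decomposition. We give a short proof that works for every $\R$. Its
main step shows that the expansion of $\R$ by the Rolle leaves of its
definable $1$-forms is already model complete. This is reduced to
linear algebra over a ring of bounded germs.
\end{abstract}

\maketitle

\section*{Introduction}

This paper is about the sets obtained from an o-minimal structure by
solving pfaffian equations in succession. Their finiteness properties
go back to Khovanskii \cite{kho} and to Moussu and Roche \cite{mr}.
After work of Wilkie \cite{wil} and of Lion and Rolin \cite{lr},
Speissegger \cite{spe} showed that they generate an o-minimal
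structure, the pfaffian closure. These proofs describe the definable
sets by means of limits. Lion and Speissegger \cite{ls} showed, under
an analyticity hypothesis, that projections suffice; see \cite{notes}
for a survey of related results. We begin with the definitions needed
for their theorem.

Let $M\subseteq\RR^n$ be a $C^2$-manifold and $e$ a $C^1$ field of
hyperplanes in $TM$. A \textbf{leaf} of $e$ is a maximal connected
immersed integral manifold of $e$. It is a \textbf{Rolle leaf} if it
is closed and embedded in $M$, and no $C^1$-curve $[0,1]\to M$ that is
everywhere transverse to $e$ has both endpoints on it. The leaves of a
nonsingular $1$-form are those of its kernel.

Fix an o-minimal expansion $\R$ of the real field. Let $M$ be
definable, and let $TM=e_0\supseteq\dots\supseteq e_k$ be definable
$C^1$ distributions on $M$, with $e_j$ of codimension $j$. Suppose
that $V_0=M$ and that $V_j$ is a Rolle leaf of $e_j$ on $V_{j-1}$ for
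$j=1,\dots,k$. Then we call $V_k$ a \textbf{nested Rolle leaf} over
$\R$. A set is \textbf{nested subpfaffian} over $\R$ if it is a
coordinate projection of a finite union of sets $A\cap V$, with $A$
definable and $V$ a nested Rolle leaf. The expansion of $\R$ by all
nested Rolle leaves is denoted by $\N(\R)$.

By a \textbf{simple leaf} over $\R$ we mean a Rolle leaf of a
definable, nonsingular $1$-form of class $C^1$ on some $\RR^n$. Put
$\R_0:=\R$, and let $\R_{i+1}$ be the expansion of $\R_i$ by all simple
leaves over $\R_i$. The union $\P(\R)$ of these structures is the
\textbf{pfaffian closure} of $\R$.

\begin{mainthm}
A set is nested subpfaffian over $\R$ if and only if it is definable
in $\P(\R)$. Consequently, the nested subpfaffian sets over $\R$ are
closed under complementation, and $\N(\R)$ is model complete.
\end{mainthm}

For $\R$ with analytic cell decomposition, this is the Main Theorem of
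\cite{ls} together with its Corollary~1. The general case is left open
there. The proof in \cite{ls} has two long parts. The first covers the
frontier of a nested leaf by nested integral manifolds, using
Hausdorff limits, iterated blowings-up and an induction on a degree.
The second restores the Rolle property by Haefliger's theorem. It
requires cutting nested leaves into simply connected pieces, and hence
a separate cell decomposition theorem of Gabrielov type.

We avoid both parts by never taking the frontier of a nested leaf.
Call a set \textbf{subpfaffian} over $\R$ if it is a coordinate
projection of a finite union of sets $A\cap L_1\cap\dots\cap L_s$,
with $A$ definable, $s\ge0$ and each $L_j$ a simple leaf over $\R$.

\begin{thmone}
The subpfaffian sets over $\R$ are closed under complementation. They
are therefore exactly the sets definable in $\R_1$.
\end{thmone}

In particular $\R_1$ is model complete, which is listed as unknown in
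\cite{blog}. The Main Theorem follows by applying Theorem~1 to each
$\R_i$ (Section~\ref{conclusion}). As in the work of Gabrielov
\cite{gab} and Wilkie \cite{wil}, Theorem~1 comes down to a statement
about boundaries.

\begin{propone}
The boundary of a subpfaffian set is contained in a subpfaffian set
with empty interior.
\end{propone}

To prove this, we work with points $y$ of elementary extensions of
$\P(\R)$. We call $y$ dependent if a nontrivial linear combination of
the $dy_i$ is a sum of integrable forms that vanish from the point of
view of $\P(\R)$. A point of a subpfaffian set that is not interior to
it is dependent, and every dependent point lies in a subpfaffian set
with empty interior (Section~\ref{differentials}). The new observation
is that \emph{dependence passes to limits}: a limit of a sum of such
forms is again such a sum (Section~\ref{limits}). Thus taking a limit
creates no nesting. The Rolle property is then needed only on
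definable open sets, where an elementary argument provides it
(Section~\ref{charts}).

\begin{conv}
We write $\P$ for $\P(\R)$. ``Definable'' means definable in $\R$, and
``$\T$-definable'' means definable in $\T$, both with real parameters.
Leaves and subpfaffian sets are over $\R$ unless we say otherwise. The
letter $\Pi$ denotes a coordinate projection, and $\bd X$ is the
closure of $X$ minus its interior. A sign is one of $+$, $-$, $0$.
Note that integral manifolds of $C^1$ distributions are of class
$C^2$.

We use no result of \cite{ls}. Besides the theorem of Frobenius and
the basic theory of o-minimal structures (cell decomposition,
dimension, definable choice and definable closure), we use four facts,
valid for every o-minimal expansion $\T$ of the real field.
\begin{itemize}
\item[(F1)] The structures $\T_i$ and $\P(\T)$ are o-minimal
\cite[Section 4]{spe}.
\item[(F2)] If $A\subseteq\RR^{n+k}$ is $\T$-definable and $f$ is a
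$k$-tuple in an elementary extension of $\T$, then
$\{x\in\RR^n:(x,f)\in A\}$ is $\T$-definable \cite{ms}.
\item[(F3)] For every $\T$-definable $g:\RR^{n+1}\to\RR$ there is a
$\T$-definable $\psi:\RR\to\RR$ such that, for each $x$, we have
$|g(x,t)|<\psi(t)$ for all large $t$ \cite[Section 4]{dm}.
\item[(F4)] If $Z\subseteq\RR^n$ is $\T$-definable with empty
interior, then after a linear change of coordinates all fibers of $Z$
over $\RR^{n-1}$ are finite \cite[Chapter 7, Section 4]{vdd}.
\end{itemize}
The first two are also used in \cite{ls}, and the last two are
elementary.
\end{conv}

\section{Preliminaries}

We record how Rolle leaves pull back; compare \cite[Section 1]{spe}.

\begin{lemma}\label{pullback}
Let $V$ be a Rolle leaf of $e$ on $M$, and let $f:N\to M$ be a
$C^2$-map on a connected $C^2$-manifold.
\begin{enumerate}
\item If $df$ maps $TN$ into $e$, then $f^{-1}(V)$ is empty or equal
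to $N$.
\item If $f$ is everywhere transverse to $e$, then each component of
$f^{-1}(V)$ is a Rolle leaf of $(df)^{-1}(e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In local coordinates with $V=\{z=0\}$, the field $e$ is given by
$dz=\sum a_i(x,z)\,dx_i$, where the $a_i$ are $C^1$ and $a_i(x,0)=0$.
By uniqueness for ordinary differential equations, a curve tangent to
$e$ that meets $V$ stays in $V$. So in (1) the closed set $f^{-1}(V)$
is also open. In (2), each component is a closed, connected integral
hypersurface. It is maximal by the same uniqueness argument, and it is
Rolle because $f$ maps transverse curves to transverse curves.
\end{proof}

\begin{cor}\label{closure}
The subpfaffian sets include the definable sets and are closed under
finite unions, intersections and products, and under images and
preimages by definable maps. The same holds for the nested subpfaffian
sets.
\end{cor}

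\begin{proof}
For definable sets, take $s=0$, or $k=0$ and $M=\RR^n$. If $L$ is a
simple leaf, so is $L\times\RR^l$, by Lemma~\ref{pullback}(2). Let
$(V_j)_{j\le k}$ and $(W_j)_{j\le l}$ define nested Rolle leaves.
Passing to components, we may take $V_0$ and $W_0$ connected. Then the
chain
\[
V_0\times W_0\supseteq\dots\supseteq V_k\times W_0\supseteq\dots
\supseteq V_k\times W_l
\]
defines a nested Rolle leaf, by the same lemma. So both classes are
closed under products and, after adding factors $\RR$, under unions.
They are clearly closed under projections and under intersection with
definable sets. The remaining operations are composed of these.
\end{proof}

\section{Rolle charts}\label{charts}

In this section we prove the following generic form of the definable
Haefliger theorem of Lion and Speissegger \cite{hae}. Their theorem
covers all of $U$. Discarding a nowhere dense set allows a short
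proof.

\begin{prop}\label{rolle}
Let $\omega$ be a definable, nonsingular $1$-form of class $C^1$ on an
open set $U\subseteq\RR^m$, with $\omega\wedge d\omega=0$. Then a dense
subset of $U$ is a finite union of open sets $U'$, each definably
$C^2$-diffeomorphic to $\RR^m$, such that every leaf of $\omega$ on
$U'$ is Rolle. In particular, these leaves are subpfaffian.
\end{prop}

We first construct a continuous first integral on certain boxes, using
exit maps in the manner of Wa\.zewski \cite{waz}.

\begin{lemma}\label{box}
Let $\omega=\sum b_i\,dx_i$ be of class $C^1$, with
$\omega\wedge d\omega=0$ and $b_m>0$, on a neighbourhood of
$Q=[0,1]^m$. Assume that $b_i$ has constant sign on
$[0,1]^i\times\{v\}$ for each $i<m$ and each $v\in\{0,1\}^{m-i}$. Then
there is a continuous $\rho:Q\to\RR$ that is injective on each
vertical segment $\{x\}\times[0,1]$ and constant on each path in $Q$
contained in a leaf.
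\end{lemma}

\begin{proof}
For $i=m-1,\dots,0$ we construct an oriented arc $\Gamma_i$, made of
edges of $[0,1]^{m-i}$, such that $\omega$ is positive along
$\{x\}\times\Gamma_i$ for all $x\in[0,1]^i$. Put
$\Gamma_{m-1}:=[0,1]$. If $\Gamma_i$ runs from $p$ to $q$, let
$\Gamma_{i-1}$ consist of the following pieces, in this order:
\begin{itemize}
\item $[0,1]\times\{p\}$, included only if $b_i>0$ on
$[0,1]^i\times\{p\}$;
\item $\{1\}\times\Gamma_i$;
\item $[0,1]\times\{q\}$ reversed, included only if $b_i<0$ on
$[0,1]^i\times\{q\}$.
\end{itemize}

For $x\in[0,1]^{i-1}$, view $\{x\}\times[0,1]\times\Gamma_i$ as a
rectangle with coordinates $x_i$ and $s$, the arc length on
$\Gamma_i$. It has one square for each edge of $\Gamma_i$. On each
square, $\omega=0$ is a $C^1$ equation $ds/dx_i=-b_i/c$ with $c>0$.
Along a side shared by two squares, both right-hand sides have the
constant sign of $-b_i$. So either this side is a solution that no
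other solution meets, or solutions cross it transversally in one
direction. Hence solutions are unique, forwards and backwards, and
depend continuously on $x$ and the initial point.

As $x_i$ increases, each solution leaves the rectangle. It does so
exactly when it reaches $\{x\}\times\Gamma_{i-1}$, and transversally.
The exit point thus defines a continuous map
\[
\rho_i:[0,1]^i\times\Gamma_i\longrightarrow
[0,1]^{i-1}\times\Gamma_{i-1}
\]
that keeps each point in its leaf. By backward uniqueness, $\rho_i$
maps $\{(x,x_i)\}\times\Gamma_i$ injectively into
$\{x\}\times\Gamma_{i-1}$. So
$\rho:=\rho_1\circ\dots\circ\rho_{m-1}:Q\to\Gamma_0$ is injective on
vertical segments. A leaf meets the transverse arc $\Gamma_0$ in a
countable set, so $\rho$ is constant on paths in a leaf. Finally,
identify $\Gamma_0$ with an interval.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rolle}]
Every open $C^2$-cell in $\RR^i$ is the image of $(0,1)^i$ under a
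definable $C^2$-diffeomorphism $\psi$ such that $\psi_l$ depends only
on $x_1,\dots,x_l$ and increases with $x_l$. By cell decomposition,
after permuting coordinates and changing the sign of $\omega$ if
needed, we may therefore assume that $U=(0,1)^m$ and
$\omega=\sum b_i\,dx_i$ with $b_m>0$.

By a \emph{corner} at $v=(v_{i+1},\dots,v_m)\in\{0,1\}^{m-i}$ we mean
a subset of $U$ given by successive conditions
$|x_l-v_l|<h_l(x_1,\dots,x_{l-1})$, for $l=i+1,\dots,m$, with $h_l$
positive and continuous. For $i=m-1,\dots,1$ in turn, we arrange that
\begin{itemize}
\item[$(*_i)$] for each $v\in\{0,1\}^{m-i}$, the function $b_i$ has
constant sign on some corner at $v$.
\end{itemize}
Take a $C^2$-cell decomposition compatible with $U$ and the sign of
$b_i$. It suffices to treat $D\times(0,1)^{m-i}$ for each open cell
$D\subseteq(0,1)^i$ of the induced decomposition. Pull back by
$\psi\times\mathrm{id}$, with $\psi:(0,1)^i\to D$ as above. This
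composes $b_i,\dots,b_m$ with $\psi\times\mathrm{id}$ and multiplies
$b_i$ by a positive function, so it preserves $b_m>0$ and $(*_l)$ for
$l>i$. The cells over $D$ obtained by taking the lowest or the highest
band in $(0,1)$ at each step become corners. This gives $(*_i)$.

Suppose now that a transverse curve $\gamma$ in $U$ has both endpoints
in one leaf, and join them by a path in that leaf. Choose
$\epsilon_1,\dots,\epsilon_m$ successively so small that
$Q:=\prod[\epsilon_l,1-\epsilon_l]$ contains both paths in its
interior, and that each face
$\prod_{l\le i}[\epsilon_l,1-\epsilon_l]\times\{\text{vertex}\}$ lies
in the corresponding corner. After rescaling, Lemma~\ref{box} gives a
function $\rho$ on $Q$, and $\rho(\gamma(0))=\rho(\gamma(1))$. But each
point of $\gamma$ has a flow box in $Q$ whose plaques all meet one
vertical segment, and $\rho$ takes distinct values on these plaques.
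So $\rho\circ\gamma$ is locally injective, hence strictly monotone, a
contradiction.

It follows in particular that a leaf contains at most one plaque of
any flow box. So each leaf is closed and embedded, and therefore
Rolle.
\end{proof}

\section{Pfaffian differentials}\label{differentials}

Let $K$ be an elementary extension of $\P$. A $\P$-definable set or
map and its extension to $K$ are denoted by the same letter. We use
the differentials dual to the derivations compatible with an o-minimal
structure, for which see \cite{fk}. Here is the construction.

Let $\T$ be $\R$ or $\P$, and fix a basis $B$ of $K$ over $\RR$ for
definable closure in $\T$. Call a tuple $\beta$ of distinct elements
of $B$ \textbf{basic}. Every tuple in $K$ has the form $g(\beta)$ with
$g$ a $\T$-definable map and $\beta$ basic. A basic tuple lies in no
$\T$-definable set with empty interior. Hence any $\T$-definable
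property of $\beta$ holds \textbf{near} $\beta$, that is, on an open
$\T$-definable cell containing $\beta$. Likewise $g$ is $C^p$ near
$\beta$, for any given finite $p$.

Let $\Omega_\T(K)$ be the $K$-vector space with basis the symbols
$db$, $b\in B$. For $a=g(\beta)\in K$, the element
$da:=\sum\partial_ig(\beta)\,d\beta_i$ is well defined. If $\omega$ is
a $\T$-definable form on an open set containing a tuple $a$, let
$\omega[a]$ be the element of the exterior algebra of $\Omega_\T(K)$
obtained by substituting $a$ for the variables. Every element of this
algebra is some $\omega[\beta]$, and we put
$d(\omega[\beta]):=(d\omega)[\beta]$. The chain rule gives
\[
\omega[g(a)]=(g^*\omega)[a],\qquad d(\omega[a])=(d\omega)[a]
\]
for $\T$-definable $g$ and $\omega$ of class $C^1$.

Any map from $K$ to a $K$-vector space that obeys the chain rule for
$\T$-definable $C^1$-functions is the composite of $d$ and a unique
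linear map. So $\Omega_\T(K)$ does not depend on $B$, and there is a
linear map $\Omega_\R(K)\to\Omega_\P(K)$ sending each $da$ to $da$.

\begin{df}
An element $\eta\in\Omega_\R(K)$ is \textbf{null} if its image in
$\Omega_\P(K)$ is zero. It is \textbf{pfaffian} if it is null and
$\eta\wedge d\eta=0$. Let $N(K)$ be the span of the pfaffian elements.
A point $y\in K^n$ is \textbf{dependent} if $dy_1,\dots,dy_n$ are
linearly dependent modulo $N(K)$.
\end{df}

Note that scalar multiples of pfaffian elements are pfaffian.

\begin{expl}\label{leafform}
Let $L$ be a simple leaf of a definable form $\omega$, and let
$a\in L$ be a point over $K$. Then $\omega[a]$ is pfaffian. Indeed,
$\omega$ and hence $d\omega$ restrict to zero on $L$, so
$\omega\wedge d\omega$ vanishes at each point of $L$. Moreover, write
$a=g(\beta)$ with respect to $\T=\P$. Near $\beta$, the map $g$ takes
its values in $L$, so $g^*\omega=0$ there.
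\end{expl}

\begin{lemma}\label{interior}
Let $X\subseteq\RR^n$ be subpfaffian. If $y\in K^n$ lies in $X$ but
not in its interior, then $y$ is dependent.
\end{lemma}

\begin{proof}
We may assume that $X=\Pi(A\cap L_1\cap\dots\cap L_s)$, where $L_j$ is
a simple leaf of $\omega_j$. Choose $a\in A\cap\bigcap L_j$ above $y$,
and write $a=g(\beta)$ with respect to $\T=\R$. Choose $J$ such that
the $\omega_j[a]$ with $j\in J$ form a basis of the span of all
$\omega_j[a]$.

Suppose that $y$ is not dependent. Restrict $g$ to an open definable
cell containing $\beta$ on which it is $C^2$, takes values in $A$, and
satisfies the following at every point: the forms $g^*\omega_j$,
$j\in J$, span all the $g^*\omega_j$, and together with the $n$
components of $d(\Pi\circ g)$ they are linearly independent. Then
$Y:=\bigcap_{j\in J}g^{-1}(L_j)$ is a manifold on which $\Pi\circ g$
is a submersion and all $g^*\omega_j$ vanish. By
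Lemma~\ref{pullback}(1), the set $Y':=\bigcap_{j\le s}g^{-1}(L_j)$ is
a union of components of $Y$. So $\Pi(g(Y'))$ is an open
$\P$-definable subset of $X$ containing $y$, a contradiction.
\end{proof}

\begin{lemma}\label{thin}
Every dependent $y\in K^n$ lies in a subpfaffian set with empty
interior.
\end{lemma}

\begin{proof}
Some nontrivial linear combination of the $dy_i$ is a sum of $s\ge0$
nonzero pfaffian elements. Express all terms by one tuple $\beta$,
basic for $\R$, with $y=g(\beta)$. On an open definable cell $U$
containing $\beta$ we obtain an identity of definable $C^1$ forms
\[
c_1\,dg_1+\dots+c_n\,dg_n=\omega_1+\dots+\omega_s.
\]
Here $(c_1,\dots,c_n)$ and the $\omega_j$ vanish nowhere,
$\omega_j\wedge d\omega_j=0$, and $\omega_j[\beta]$ is null. By
Proposition~\ref{rolle}, $\beta$ lies in an open definable set
$U_j\subseteq U$ on which all leaves of $\omega_j$ are subpfaffian.

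Now write $\beta=p(\gamma)$ with respect to $\T=\P$. Since the
$\omega_j[\beta]$ are null, $\gamma$ lies in an open $\P$-definable
cell $D$ such that $p$ is $C^2$ on $D$, $p(D)\subseteq U\cap\bigcap
U_j$, and all $p^*\omega_j$ vanish on $D$. As $D$ is connected, $p(D)$
lies in a single leaf $L_j$ of $\omega_j$ on $U_j$. So $\beta$ lies in
the subpfaffian set $Y:=U\cap\bigcap L_j$, and $y$ lies in the
subpfaffian set $g(Y)$. On each $\P$-definable $C^1$-cell in $Y$ the
form $\sum c_i\,dg_i$ vanishes, so $g$ has rank less than $n$ there.
Hence $g(Y)$ has empty interior.
\end{proof}

\section{Limits of pfaffian differentials}\label{limits}

We keep $K$, and we let $H$ be the field of germs at $t=0^+$ of
functions $K\to K$ definable with parameters in $K$, in the language
of $\P$. By definable choice, $H$ is an elementary extension of $K$: a
formula holds of germs if and only if it holds of their values for all
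small $t>0$. We write $a'$ for $da/dt$.

Let $\O\subseteq H$ be the ring of germs bounded by an element of $K$.
It is a valuation ring, and each $a\in\O$ has a limit $\bar a\in K$.
Let $F\subseteq H$ be the field of germs definable with real
parameters; it is closed under differentiation. Let
$Z_\T\subseteq\Omega_\T(H)$ be the $H$-span of the $df$ with $f\in F$.

The first lemma says that linear relations between differentials pass
to the limit. It is a version of the generic validity of Whitney's
condition~(a).

\begin{lemma}\label{residue}
Let $\T$ be $\R$ or $\P$, and let $a,b\in\O^q$. If
$\sum a_l\,db_l\in Z_\T$, then $\sum\bar a_l\,d\bar b_l=0$ in
$\Omega_\T(K)$.
\end{lemma}

\begin{proof}
Put $\lambda:=\sum x_l\,dy_l$ on $\RR^{2q}$. Choose a basis of $H$
extending one of $F$, and write $(a,b)=g(f,\beta)$, where $(f,\beta)$
is basic and $f$ is its part in $F$. By hypothesis, $(f,\beta)$ lies
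in an open $\T$-definable set $U$ on which $g(u,v)$ is $C^1$ and
$g^*\lambda$ has no terms in $dv$. Put
\[
X_t:=\{g(f(t),v):(f(t),v)\in U\},\qquad
X:=\{z\in\RR^{2q}:\lim_{t\to0^+}\dist(z,X_t)=0\}.
\]
The same formula defines the extension of $X$ to $K$, so
$(\bar a,\bar b)\in X$. By (F2), the set of real $(z,\epsilon)$ with
$\dist(z,X_t)<\epsilon$ for all small $t$ is $\T$-definable. Hence so
is $X$.

We claim that $\lambda$ vanishes along every $\P$-definable
$C^1$-curve $z(s)$ in $X$. Choose $v(s,t)$ definably in $\P$ such that
$(f(t),v(s,t))\in U$ and $z(s,t):=g(f(t),v(s,t))$ tends to $z(s)$ as
$t\to0$. For all but finitely many $s$, the map $v$ is $C^1$ at
$(s,t)$ for small $t$, and then $\lambda$ vanishes on
$\partial_sz(s,t)$. Also, $\partial_sz(s,t)\to\partial_sz(s)$ for all
but finitely many $s$. Otherwise, by cell decomposition, some
coordinate $r$ of $z(s,t)-z(s)$ would be $C^1$ with
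$|\partial_sr|>\delta>0$ on a rectangle $[s_1,s_2]\times(0,\tau)$.
This contradicts $r(s_2,t)-r(s_1,t)\to0$. The claim follows.

Write $(\bar a,\bar b)=G(\gamma)$, with $G$ a $\T$-definable map and
$\gamma$ basic in $K$. Near $\gamma$, the map $G$ is $C^1$ with values
in $X$. By the claim, $G^*\lambda=0$ there, so
$\lambda[\bar a,\bar b]=0$.
\end{proof}

From now on $Z:=Z_\R$. Let $\Lambda\subseteq\Omega_\R(H)$ be the
$\O$-module of all
\begin{equation}\label{bounded}
\eta=\sum a_l\,db_l+\zeta,\qquad a_l,b_l\in\O,\quad\zeta\in Z.
\end{equation}
By Lemma~\ref{residue} for $\R$, the \textbf{limit}
$\bar\eta:=\sum\bar a_l\,d\bar b_l\in\Omega_\R(K)$ is well defined. It
is additive in $\eta$, and $\overline{c\eta}=\bar c\,\bar\eta$ for
$c\in\O$. By Lemma~\ref{residue} for $\P$, the limit of a null element
is null.

Next we differentiate with respect to $t$. A \textbf{gauge} is a germ
$h\in F$ with $h\to0$ and $h'>0$. Sums of gauges are gauges.

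\begin{lemma}\label{lie}
There is an additive map $\eta\mapsto\eta'$ on $\Omega_\R(H)$, with
$(c\eta)'=c'\eta+c\eta'$ for $c\in H$, such that
\begin{enumerate}
\item if $\omega$ is pfaffian, then $\omega'\in H\omega$;
\item if $\eta\in\Lambda$, then $\eta'/h'\in\Lambda$ for some gauge
$h$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $a\mapsto a'$ obeys the chain rule for $\P$-definable
functions. So there is a linear form $\iota$ on $\Omega_\R(H)$ with
$\iota(da)=a'$, and it vanishes on null elements. Write $\iota$ also
for contraction with this form, and put
$\eta':=\iota(d\eta)+d(\iota\eta)$. Then
\[
(a\,db)'=a'\,db+a\,d(b').
\]
This gives the product rule and shows that $\zeta'\in Z$ for
$\zeta\in Z$.

(1) We have $\iota\omega=0$ and $d\omega=\alpha\wedge\omega$ for some
$\alpha$. Hence $\omega'=(\iota\alpha)\,\omega$.

(2) Let $b\in\O$. The germ $|b-\bar b|+t$ is increasing and tends to
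$0$. By (F3), every positive germ in $H$ exceeds a positive germ in
$F$. Apply this to the compositional inverse of $|b-\bar b|+t$, and
invert again. We obtain a gauge $h\ge|b-\bar b|$, and $b'/h'\in\O$ by
l'H\^opital's rule. Given $\eta$ as in \eqref{bounded}, a sum $h$ of
such gauges works for all $a_l$ and $b_l$. Since $dh'\in Z$,
\[
\eta'/h'\equiv\sum\big((a_l'/h')\,db_l+a_l\,d(b_l'/h')\big)
\pmod Z.\qedhere
\]
\end{proof}

The next proposition is the heart of the paper. The idea of applying a
Lie derivative to a minimal linear relation between differentials
comes from Ax \cite{ax}.

\begin{prop}\label{key}
The limit of every element of $\Lambda\cap N(H)$ belongs to $N(K)$.
\end{prop}

\begin{proof}
The given element lies in the span of linearly independent pfaffian
elements $\omega_1,\dots,\omega_s$. By Lemma~\ref{lie}(1), we have
$\omega_i'=\mu_i\omega_i$ with $\mu_i\in H$. For
$I\subseteq\{1,\dots,s\}$, put
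\[
\Lambda_I:=\Lambda\cap\sum_{i\in I}H\omega_i,\qquad
S_I:=\sum_{J\subsetneq I}\overline{\Lambda_J}.
\]
Call $\eta\in\Lambda_I$ \emph{new for} $I$ if $\bar\eta\notin S_I$. By
induction on $|I|$, the space $\overline{\Lambda_I}$ is spanned by
limits of elements that are new for subsets of $I$. These limits are
null. So it suffices to take $\eta=\sum_{i\in I}c_i\omega_i$ new for
$I$ and to prove that $\bar\eta\wedge d\bar\eta=0$. Note that
$I\ne\emptyset$ and that all $c_i$ are nonzero.

\medskip\noindent\textbf{Claim 1:} Let
$\xi=\sum_{j\in I}p_j\omega_j\in\Lambda_I$ and $i\in I$. Then
$p_i/c_i\in\O$, and $p_i/c_i\to0$ if $\bar\xi\in S_I$.
\medskip

Suppose that $p_i/c_i$ does not tend to $0$, so that
$w:=c_i/p_i\in\O$. Then $\eta-w\xi\in\Lambda_{I\setminus\{i\}}$, so
$\bar\eta-\bar w\bar\xi\in S_I$. Since $\eta$ is new, $\bar w\ne0$ and
$\bar\xi\notin S_I$. This proves Claim~1.

\medskip\noindent\textbf{Claim 2:} $S_I=0$.
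\medskip

For a suitable gauge $h$, the element
$\eta'/h'=\sum(c_i'+\mu_ic_i)\,\omega_i/h'$ lies in $\Lambda_I$. So
Claim~1 gives
\begin{equation}\label{logder}
c_i'/c_i+\mu_i\in h'\O\qquad\text{for } i\in I.
\end{equation}
If $S_I\ne0$, then some $\xi=\sum_{j\in J}p_j\omega_j$ is new for some
$J\subsetneq I$. Pick $i\in J$ and put $u:=p_i/c_i\ne0$. By Claim~1,
$u\to0$. On the other hand, \eqref{logder} also holds for $\xi$ and
$J$, with another gauge. Subtracting the two relations eliminates
$\mu_i$ and gives $|u'/u|\le C\tilde h'$, where $C\in K$ and $\tilde h$
is the sum of the two gauges. Thus $\log|u|$, which is defined because
$\P$ defines the logarithm, is bounded. This contradicts $u\to0$ and
proves Claim~2.
\medskip

Now fix $i\in I$ and put $V:=Z+\sum_{j\in I\setminus\{i\}}H\omega_j$.
Writing $d\omega_j=\alpha_j\wedge\omega_j$, we have
$d\eta=\sum_j(dc_j+c_j\alpha_j)\wedge\omega_j$. In the exterior algebra
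of $\Omega_\R(H)/V$, both $\eta$ and $d\eta$ are therefore multiples
of $\omega_i$, and $\eta\wedge d\eta=0$. With $\eta$ written as in
\eqref{bounded}, both $\zeta$ and $d\zeta$ vanish in this algebra, so
\begin{equation}\label{wedge}
\sum_{l,k}a_l\,db_l\wedge da_k\wedge db_k=0
\quad\text{in }{\textstyle\bigwedge^3_H}\big(\Omega_\R(H)/V\big).
\end{equation}
Let $E\subseteq\Omega_\R(H)/V$ be the $\O$-module generated by the
classes of the $da_l$ and $db_l$. It is finitely generated and
torsion-free over a valuation ring, hence free, and a basis of $E$
remains independent over $H$. So \eqref{wedge} already holds in
$\bigwedge^3_\O E$. By Claim~2, the limit map vanishes on
$\Lambda\cap V=Z+\Lambda_{I\setminus\{i\}}$, so it induces an
$\O$-linear map $E\to\Omega_\R(K)$. Applying its third exterior power
to \eqref{wedge} gives $\bar\eta\wedge d\bar\eta=0$.
\end{proof}

\section{Boundaries and complements}

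We now combine the results of the last two sections.

\begin{proof}[Proof of Proposition 1]
The boundary of a finite union lies in the union of the boundaries. So
we may assume that the given set is
$X=\Pi(A\cap L_1\cap\dots\cap L_s)\subseteq\RR^n$ with $A$ a cell.
Write $A$ as the union of a definable family of compact sets $A_t$,
$t>0$, that grow as $t$ decreases. The sets
$X_t:=\Pi(A_t\cap L_1\cap\dots\cap L_s)$ are compact with union $X$,
and $\widetilde X:=\{(x,t):t>0,\ x\in X_t\}$ is subpfaffian.

Let $K$ be an elementary extension of $\P$, and let $y\in K^n$ lie in
$\bd X$. For small $t>0$ in $K$, choose definably a point $z(t)$ of
$X_t$ nearest to $y$. Then $z(t)\to y$. Moreover, $z(t)$ is not
interior to $X_t$. If $z(t)\ne y$, this is because it is a nearest
point, and otherwise it is because $y$ is not interior to $X$.

The germ $(z,t)\in H^{n+1}$ thus lies in $\widetilde X$ but not in its
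interior. Lemma~\ref{interior}, applied in $H$, gives a nontrivial
relation
\[
\eta:=c_1\,dz_1+\dots+c_n\,dz_n+c\,dt\in N(H).
\]
Since $\iota(dt)=1$, the element $dt$ is not null, so some $c_i$ is
nonzero. After scaling, $\max|c_i|=1$. Then $\eta\in\Lambda$, and
Proposition~\ref{key} gives $\sum\bar c_i\,dy_i\in N(K)$ with
$\max|\bar c_i|=1$. So $y$ is dependent, and by Lemma~\ref{thin} it
lies in a subpfaffian set with empty interior.

As $K$ and $y$ were arbitrary, the compactness theorem shows that
finitely many such sets cover $\bd X$. Their union has empty interior
because $\P$ is o-minimal.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Let $X\subseteq\RR^n$ be subpfaffian. We use induction on $n$, the
case $n=0$ being clear. Let $Y\supseteq\bd X$ be subpfaffian with
empty interior. By (F4), we may assume that the fibers $Y_x$,
$x\in\RR^{n-1}$, are finite, and hence of bounded cardinality. The
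sets $\{x:|Y_x|\ge j\}$ are subpfaffian by Corollary~\ref{closure}. By
induction, so are the sets $B_j:=\{x:|Y_x|=j\}$.

Partition each $B_j\times\RR$ according to the position of the last
coordinate relative to the points $y_1<\dots<y_j$ of $Y_x$. Each of
the $2j+1$ pieces $E$ is subpfaffian, as one sees by quantifying
existentially over $y_1,\dots,y_j$. Each nonempty fiber of $E$ is
either a point or an interval that avoids $\bd X$. So it lies in $X$
or is disjoint from $X$. With $\Pi:\RR^n\to\RR^{n-1}$, we get
\[
E\setminus X=E\cap\Pi^{-1}\big(\RR^{n-1}\setminus\Pi(E\cap X)\big),
\]
which is subpfaffian by induction. Hence so is $\RR^n\setminus X$. The
second assertion follows from the first and Corollary~\ref{closure}.
\end{proof}

\section{Conclusion}\label{conclusion}

It remains to compare nested leaves with the structures $\R_i$. The
two lemmas below correspond to steps in Sections 3 and 11 of
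\cite{ls}, and the first uses Khovanskii's finiteness argument.

Suppose that finitely many $\T$-definable fields $e$ of linear
subspaces are given on a $\T$-definable set. Then this set has a
finite partition into \textbf{adapted} $C^2$-cells $C$, meaning that
each $e\cap TC$ is $C^1$ of constant dimension. Indeed, on any cell
this can be achieved off a subset of smaller dimension, and one
concludes by induction.

\begin{lemma}\label{definable}
Every nested Rolle leaf over $\R$ is $\P$-definable.
\end{lemma}

\begin{proof}
By induction on $k$, it suffices to treat a Rolle leaf $V$ of a
$\P$-definable hyperplane field $e$ on a $\P$-definable manifold. Let
$C$ be an adapted cell. If $C$ is tangent to $e$, then $V\cap C$ is
empty or equal to $C$, by Lemma~\ref{pullback}(1). Otherwise, identify
$C$ with $\RR^p$. As $\RR^p$ is simply connected, $e\cap TC$ has a
$C^1$ unit normal field. Its graph is a component of a $\P$-definable
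set, so it is definable in some $\R_i$. By Lemma~\ref{pullback}(2),
each component of $V\cap C$ is then a simple leaf over $\R_i$.

It remains to show that there are finitely many components. The set of
$(x,c)\in\RR^{2p}$ with $x-c$ orthogonal to $e(x)\cap T_xC$ has
dimension $p+1$. So for some $c$ its fiber $B$ has dimension at most
$1$. Every component of $V\cap C$ meets $B$, at a point nearest to
$c$. Partition $B$ into adapted points and arcs. A tangent arc lies in
$V$ or misses $V$, and a transverse arc meets $V$ at most once, by the
Rolle property. So each piece of $B$ meets at most one component.
\end{proof}

\begin{lemma}\label{nest}
Let $L$ be a Rolle leaf of a nonsingular $C^1$ form $\sum w_i\,dx_i$
on $\RR^n$. If the graph of $w=(w_1,\dots,w_n)$ is nested subpfaffian
over $\R$, then so is $L$.
\end{lemma}

\begin{proof}
The graph is a finite union of images of sets $A\cap V_k$ under
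$(x,u,z)\mapsto(x,u)$, where $V_0\supseteq\dots\supseteq V_k$ and
$e_0,\dots,e_k$ define a nested Rolle leaf and $A\subseteq V_0$ is
definable. For each of these sets, put
\[
V_{k+1}:=\{(x,u,z)\in V_k:x\in L\},\qquad
e_{k+1}:=e_k\cap\ker\Big(\sum u_i\,dx_i\Big).
\]
Then $e_{k+1}$ is definable, and $L$ is the union of the projections
of the sets $A\cap V_{k+1}$. Partition $A$ into definable cells $C$
adapted to $e_0,\dots,e_{k+1}$. By Lemma~\ref{definable}, $V_k$ and
$w$ are $\P$-definable, and hence so is $L$. Thus $C\cap V_{k+1}$ has
finitely many components. We show that each of them is a nested Rolle
leaf.

Fix one, and let $W_j$ be the component of $C\cap V_j$ containing it,
for $j=0,\dots,k+1$. Then $W_0=C$. Assume that $W_{j-1}$ is an integral
manifold of $e_{j-1}\cap TC$. For $j\le k$, apply Lemma~\ref{pullback}
to the inclusion $W_{j-1}\to V_{j-1}$. For $j=k+1$, apply it to the
projection $W_k\to\RR^n$, using that $u=w(x)$ on $W_k$. In both cases,
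either $e_j\cap TC=e_{j-1}\cap TC$ and $W_j=W_{j-1}$, or $W_j$ is a
Rolle leaf of $e_j\cap TC$ on $W_{j-1}$. Deleting repetitions from
$W_0,\dots,W_{k+1}$ gives the required chain.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Nested subpfaffian sets are $\P$-definable by Lemma~\ref{definable}.
Conversely, we show by induction on $i$ that every $\R_i$-definable
set is nested subpfaffian over $\R$. For $i=0$, this is part of
Corollary~\ref{closure}. Assume that it holds for $i$. By
Lemma~\ref{nest}, every simple leaf over $\R_i$ is nested subpfaffian
over $\R$. By Corollary~\ref{closure}, so is every subpfaffian set
over $\R_i$. By Theorem~1, applied to $\R_i$, these are all the
$\R_{i+1}$-definable sets.

The nested subpfaffian sets are therefore exactly the $\P$-definable
sets, and so they are closed under complementation. In particular,
every set definable in $\N(\R)$ is existentially definable, that is,
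$\N(\R)$ is model complete.
\end{proof}

\end{document}
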